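\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The sharp cut-off for reaction-diffusion SPDEs]{The Sharp Cut-off and the Critical Behavior of Reaction-Diffusion Equations with Multiplicative White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
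\begin{document}
\begin{abstract}
We prove that stochastic reaction-diffusion equations on the circle have a single, explicit noise level that separates uniqueness from non-uniqueness of the invariant measure. This settles a problem left open by Khoshnevisan, Kim, and Mueller. At that level the solution is null recurrent. In the critical window its logarithm converges to a reflected Brownian motion, whose variance we compute in closed form, and the stationary moments vanish linearly at the transition. The proofs rest on an exact It\^o formula for the nonlinear equation.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the long-time behavior of nonnegative solutions to
\begin{equation}\label{SHE}
\partial_t w=\partial_x^2w+f(w)+\lambda g(w)\dot W\quad\text{on }(0,\infty)\times\T,\qquad w(0)=\phi.
\end{equation}
Here $\T=\R/2\mathbb Z$, $\dot W$ is space-time white noise, $\lambda>0$ is the level of the noise, and $f(0)=g(0)=0$. The standard reactions are $f(z)=z-z^2$ (Fisher--KPP) and $f(z)=z-z^3$ (Allen--Cahn). They push the solution away from zero, whereas the noise drives it toward zero.

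Zimmermann, Toral, Piro, and San Miguel \cite{ZTPS} predicted that competition of this kind causes a phase transition. Khoshnevisan, Kim, Mueller, and Shiu \cite{KKMS} proved that \eqref{SHE} has two extremal invariant laws when $\lambda$ is small, and only $\delta_0$ when $\lambda$ is large. Khoshnevisan, Kim, and Mueller \cite{KKM} then showed that, for large $\lambda$, the solution can be coupled to the parabolic Anderson model
\begin{equation}\label{PAM}
\partial_tu=\partial_x^2u+\mu u+\lambda\sigma u\dot W,\qquad \mu=f'(0+),\quad\sigma=g'(0+).
\end{equation}
They record as open the question of whether a single cut-off separates the two phases.

There is a natural guess. By Gu and Komorowski \cite{GK} and Brunet, Gu, and Komorowski \cite{BGK}, $\log u$ has Gaussian fluctuations about a line of slope
\begin{equation}\label{kappa}
\kappa=\kappa(\lambda)=\mu-\frac{(\lambda\sigma)^2}{4}-\frac{(\lambda\sigma)^4}{48}.
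\end{equation}
So $\log w$ ought to resemble a Brownian motion with drift $\kappa$ beneath a ceiling, and the cut-off ought to be the zero of $\kappa$. Two things stand in the way of a proof.
\begin{enumerate}
\item The solutions $w$ and $u$ are not ordered, because $g$ is nonlinear and $f$ need not lie below its tangent at zero.
\item The coupling in \cite{KKM} requires $w$ to decay exponentially. When $\kappa=0$ the solution keeps returning to the nonlinear region, and there is no drift to absorb the linearization errors.
\end{enumerate}

We prove that the whole picture is nevertheless correct. Instead of approximating $w$, we follow the scalar process
\begin{equation}\label{Y}
Y_t=\bE\log\int_\T w(t,x)\,\e^{\beta B(x)}\,\d x,\qquad \beta=\lambda|\sigma|/\sqrt2,
\end{equation}
where $\bE$ averages over an auxiliary Brownian bridge $B$. The Laplacian disappears from the It\^o differential of $Y$. Its drift is $\kappa$ minus an explicit loss, which vanishes when $f$ and $g$ are linear. In the critical window the accumulated loss becomes the local time of the reflected motion.

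The closest earlier results concern the case $\kappa>0$. Blessing and Rosati \cite{BR} derive negative moment bounds from a positive Lyapunov exponent when the noise is smooth in space. F\"oldes and Stacy \cite{FS} develop persistence criteria in infinite dimensions and apply them to logistic growth with space-time white noise. Our existence statement for $\kappa>0$ is of the same nature. The main new results are those at and near $\kappa=0$. For finite-dimensional diffusions, the analogous trichotomy and the linear onset of the invariant law go back to Baxendale \cite{Bax}. Physicists call the critical behavior on-off intermittency \cite{PST}.

For the linear equation, \eqref{Y} is the logarithm of the mass plus the corrector of Gu and Komorowski; see their survey \cite{GKs}. Our integration by parts is related to the one that Gu and Quastel \cite{GQ} use on the line. Along the way we prove the formula for the variance of the periodic KPZ equation that Brunet and Derrida \cite{BD} obtained by the replica method; see also Derrida and Mallick \cite{DM}. Dunlap, Gu, and Komorowski \cite{DGK} expressed this variance as an average over three Brownian bridges. We know of no earlier proof of the closed form.

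The theorems are stated in \S\ref{sec:main}, and three consequences are drawn in \S\ref{sec:cor}. A priori estimates occupy \S\ref{sec:facts}. The It\^o formula is derived in \S\ref{sec:Ito} and is turned into occupation bounds in \S\ref{sec:occ}. The theorems are proved in \S\S\ref{sec:pf1}--\ref{sec:pf2}, and the variance is computed in the appendix.

We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, and $\cN_k(X)=(\E|X|^k)^{1/k}$. The state space is
\[
\cC=\{\phi\in C(\T):\ \phi\ge0,\ \phi\not\equiv0\},
\]
with the uniform topology. The heat kernel on $\T$ is $p_t$, the transition kernel of \eqref{SHE} is $P_t=P^\lambda_t$, and the filtration is $\{\mathscr F_t\}$. The letters $c,C$ denote positive constants that may change from line to line.

\section{The Main Results}\label{sec:main}
The following is in force throughout.

\begin{assumption}\label{ass}
The functions $f,g:\R_+\to\R$ vanish at zero, and:
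\begin{enumerate}
\item $g$ is Lipschitz continuous and $\inf_{z>0}|g(z)/z|>0$;
\item $f$ is locally Lipschitz, $|f|$ grows at most polynomially, and $f(z)/z\to-\infty$ as $z\to\infty$;
\item the derivatives $\mu$ and $\sigma$ in \eqref{PAM} exist, and $\mu>0$.
\end{enumerate}
\end{assumption}

For the critical results we also need Dini's condition,
\begin{equation}\label{Dini}
\int_0^1\frac{\sE(r)}r\,\d r<\infty,\quad\text{where}\quad
\sE(r)=\sup_{0<z\le r}\Big(\Big|\frac{f(z)}z-\mu\Big|+\Big|\frac{g(z)}z-\sigma\Big|\Big).
\end{equation}
This is weaker than the hypothesis of \cite{KKM} that $\sE(r)\le C|\log r|^{-\chi}$ for some $\chi>2$. Define
\begin{equation}\label{const}
\lambda_c=\frac{\big(\sqrt{36+48\mu}-6\big)^{1/2}}{|\sigma|},\qquad
\Sigma^2(\lambda)=\frac12\int_0^\infty r^2\coth(r/2)\,\e^{-r^2/(\lambda\sigma)^2}\,\d r,
\end{equation}
and put $\Sigma=\Sigma(\lambda_c)$. Thus $\kappa(\lambda)$ has the sign of $\lambda_c-\lambda$.

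\begin{theorem}[The cut-off]\label{th:1}
The following hold for every $\phi\in\cC$.
\begin{enumerate}
\item If $\lambda>\lambda_c$, then $\|t^{-1}\log w(t)-\kappa\|_\infty\to0$ almost surely.
\item If $\lambda<\lambda_c$, then there is a unique invariant law $\pi_\lambda$ on $\cC$, and the law of $w(t)$ converges to it in total variation.
\item If $\lambda=\lambda_c$ and \eqref{Dini} holds, then $w$ is Harris recurrent on $\cC$. It has a $\sigma$-finite invariant measure $\pi_c$, unique up to a factor, and $\pi_c(\cC)=\infty$.
\end{enumerate}
Hence, under \eqref{Dini}, the invariant laws on $\cC\cup\{0\}$ are the mixtures of $\delta_0$ and $\pi_\lambda$ when $\lambda<\lambda_c$, and $\delta_0$ alone when $\lambda\ge\lambda_c$.
\end{theorem}

An \emph{observable} is a continuous $F:\cC\to\R$ such that $|F(\phi)|\le C(\|\phi\|_\infty+\|\phi\|_\infty^k)$ for some $C,k\ge1$.

\begin{theorem}[Critical behavior]\label{th:2}
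Suppose that \eqref{Dini} holds. Then $\pi_c$ integrates every observable $F$, and can be normalized so that the following are true.
\begin{enumerate}
\item As $\lambda\uparrow\lambda_c$, $\pi_\lambda(F)/\kappa(\lambda)\to\pi_c(F)$.
\item If $\phi_\lambda$ has law $\pi_\lambda$ and $\lambda\uparrow\lambda_c$, then $-\kappa(\lambda)\log\phi_\lambda$ converges in law in $C(\T)$ to a constant function whose value is exponential with mean $\Sigma^2/2$.
\item Let $w_\varepsilon$ solve \eqref{SHE} from a fixed strictly positive $\phi$, at a level $\lambda_\varepsilon$ such that $\kappa(\lambda_\varepsilon)/\varepsilon\to\alpha\in\R$ as $\varepsilon\downarrow0$. Let $X$ be a Brownian motion from $0$ with drift $\alpha$ and variance $\Sigma^2$, and set $X^*_t=\max_{s\le t}X_s$. Then
\[
\Big(\varepsilon\log w_\varepsilon(t/\varepsilon^2,x),\ \varepsilon\int_0^{t/\varepsilon^2}F(w_\varepsilon(s))\,\d s\Big)\Rightarrow\big(X_t-X_t^*,\ \pi_c(F)X_t^*\big),
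\]
for the locally uniform topology in $(t,x)\in\R_+\times\T$.
\end{enumerate}
\end{theorem}

\begin{remark}[Universality]
The cut-off and the limit of $\log w$ depend on $(f,g)$ only through $(\mu,\sigma)$. All other features of the equation enter through $\pi_c$. For instance, $z-z^2$ and $z+100z^2-z^3$ have the same cut-off, and both transitions are continuous.
\end{remark}

\section{Some Corollaries}\label{sec:cor}
The first corollary follows from Theorem \ref{th:1} and Theorem \ref{th:2}(1).

\begin{corollary}
Let $f(z)$ be $z-z^2$ or $z-z^3$, and let $g$ satisfy \eqref{Dini} with $\sigma=1$. The invariant law is unique if and only if $\lambda\ge\lambda_c=(\sqrt{84}-6)^{1/2}\approx1.779$. For each $k\ge1$ there is $c_k\in(0,\infty)$ such that $\pi_\lambda(\|\cdot\|_k^k)\sim c_k(\lambda_c-\lambda)$ as $\lambda\uparrow\lambda_c$.
\end{corollary}

\begin{corollary}
Assume \eqref{Dini}, let $\lambda=\lambda_c$ and $\phi\in\cC$, and let $Z$ be standard normal. Then, as $t\to\infty$,
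\[
\frac{\log w(t,x)}{\sqrt t}\Rightarrow-\Sigma|Z|,\qquad\frac1{\sqrt t}\int_0^tF(w(s))\,\d s\Rightarrow\Sigma\,\pi_c(F)|Z|.
\]
Moreover, $\|w(t)\|_\infty\to0$ in probability, but $\limsup_{t\to\infty}\min_\T w(t)=\infty$ a.s.
\end{corollary}

The limits come from Theorem \ref{th:2}(3), applied from time $1$, and L\'evy's theorem on $X^*-X$. The last assertion holds because $w$ returns to every neighborhood of every positive function; see \S\ref{sec:pf1}.

The third corollary concerns the linear equation and is proved in the appendix.

\begin{corollary}[The Brunet--Derrida formula]\label{cor:BD}
For every $\lambda>0$, the Gaussian limit of $t^{-1/2}(\log u(t,x)-\kappa t)$ found in \cite{GK} has variance $\Sigma^2(\lambda)$.
\end{corollary}

\section{A Few A Priori Estimates}\label{sec:facts}
For Lipschitz coefficients, well-posedness, the strong Markov property, monotonicity in $\phi$, and strict positivity at positive times are classical \cite{Walsh,Mueller,Shiga}. They carry over to \eqref{SHE} through the truncations $f(z\wedge n)$, for which part (1) of the next lemma holds uniformly in $n$; see also \cite{KKMS}. Except in Lemma \ref{lem:irr} and \S\ref{sec:pf1}, all estimates are uniform over $\lambda$ in a fixed compact subset of $(0,\infty)$.

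\subsection{Moment bounds}
Put $m(\phi)=\int_\T(\phi\wedge1)$ and $\underline m(\phi)=1\wedge\min_\T\phi$.

\begin{lemma}\label{lem:mom}
For $k\ge2$ and $\delta>0$, uniformly in $\phi\in\cC$:
\begin{enumerate}
\item $\cN_k(\sup_{t\le1}\|w(t)\|_p)\le C\|\phi\|_p$ for $p\in\{1,\infty\}$;
\item $\cN_k(\|w(t)\|_\infty)\le C\|\phi\|_1$ for $t\in[\frac14,1]$;
\item $\cN_k(\|w(1)\|_\infty)\le\delta\|\phi\|_\infty+C_\delta$;
\item $\cN_k(\sup_{t\le1}m(\phi)/m(w(t)))\le C$, and likewise for $\underline m$ when $\phi>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f(z)\le Cz$, the mild form gives $0\le w\le\e^{Ct}p_t*\phi+I$, where $I$ is the stochastic convolution of $\lambda g(w)$ with $\e^{Ct}p_t$. By Burkholder's inequality, $M(t,x)=\cN_k(w(t,x))^2$ satisfies
\[
M(t)\le C(p_t*\phi)^2+C\int_0^tp_{t-s}^2*M(s)\,\d s\qquad(t\le1).
\]
As $\|p_t\|_2^2\le Ct^{-1/2}$, the singular Gronwall lemma yields
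\begin{equation}\label{M}
\|M(t)\|_1\le Ct^{-1/2}\|\phi\|_1^2,\qquad\|M(t)\|_\infty\le C\big(\|\phi\|_\infty^2\wedge t^{-1/2}\|\phi\|_2^2\big).
\end{equation}
Kolmogorov's criterion gives $\cN_k(\sup_{s\le t}\|I(s)\|_\infty)\le Ct^{1/8}\sup_{s\le t}\|M(s)\|_\infty^{1/2}$, which proves (1) for $p=\infty$. The martingale part of $\|w(t)\|_1$ has quadratic variation at most $C\int_0^t\|w\|_2^2\,\d s$. By \eqref{M}, its maximum over $[0,t]$ has $\cN_k$-norm at most $Ct^{1/4}\|\phi\|_1$. This proves (1) for $p=1$.

The Markov property at time $t/2$ and \eqref{M} give $\|M(t)\|_\infty\le Ct^{-1}\|\phi\|_1^2$. Restarting the mild form at time $\frac18$ now proves (2).

For each $A>0$ we have $f(z)\le C_A-Az$. Use the mild form with kernel $\e^{-At}p_t$, and let $D$ be the supremum of $M(t,x)^{1/2}/(\e^{-At/2}\|\phi\|_\infty+C_A/A)$ over $[0,1]\times\T$. Then $D\le1+CA^{-1/4}D$, so $D\le2$ for large $A$. Apply (2) from time $\frac12$ to obtain (3).

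For (4), let $\underline w\le w$ start from $\phi\wedge1$. Until $\underline w$ reaches $2$ we have $|f(\underline w)|\le C\underline w$. By the short-time bounds above, the probability that $\underline w$ reaches $2$ or loses half its mass by time $t$ tends to zero with $t$, uniformly in $\phi$. Before either happens, $m(w)\ge\frac12\|\underline w\|_1>\frac14m(\phi)$.

Let $\tau$ be the first time that $m(w)=m(\phi)/4$. Given $\delta>0$, we can thus choose $\theta$ with $\sup_\phi\E\e^{-\theta\tau}\le\delta$. By the strong Markov property, $j$ successive quarterings occur by time $1$ with probability at most $\e^\theta\delta^j$. Take $\delta<4^{-k}$. For $\underline m$, start $\underline w$ from the constant $\underline m(\phi)$ and wait until $\underline w/\underline m(\phi)$ leaves $(\frac12,2)$.
\end{proof}

\subsection{Control of peaks}
Define $\Theta(\phi)=2\|\phi\|_\infty/m(\phi)$ and $\Theta_t=\Theta(w(t))$. This quantity controls both size and shape, since
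\[
\Theta(\phi)\ge\max\{1,\ \|\phi\|_\infty,\ \|\phi\|_\infty/\|\phi\|_1\}.
\]
Call $\chi:(0,\infty)\to(0,1]$ a \emph{weight} if $\chi(r)$ is nondecreasing and $\chi(r)/r$ is nonincreasing. We write $\chi_t=\chi(\|w(t)\|_1)$.

\begin{lemma}\label{lem:Theta}
For each $k\ge1$ there is a constant $K$ such that:
\begin{enumerate}
\item $\cN_k(\sup_{t\le s\le t+1}\Theta_s)\le K\Theta_0$ for all $t\ge0$;
\item $\E\sup_{T\ge1}T^{-1}\int_0^T\Theta_t^k\,\d t\le K\Theta_0^k$;
\item for all weights $\chi$ and bounded stopping times $\tau$,
\[
\E\int_0^\tau\chi_t\Theta_t^k\,\d t\le K\Theta_0^k+K\,\E\int_0^\tau\chi_t\1_{\{\Theta_t\le K\}}\,\d t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (4) of Lemma \ref{lem:mom} give $\cN_k(\sup_{t\le1}\Theta_t)\le C\Theta_0$. Note that $\|\phi\|_1\le(1+\|\phi\|_\infty)m(\phi)$. If $m(\phi)\le\delta$, parts (2) and (4) give $\cN_k(\Theta_1)\le C(1+\delta\Theta_0)$. If $m(\phi)>\delta$, parts (3) and (4) give $\cN_k(\Theta_1)\le C(\delta\Theta_0+C_\delta/\delta)$. After renaming $\delta$,
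\begin{equation}\label{contract}
\cN_k(\Theta_1)\le\delta\Theta_0+C_\delta\qquad\text{for all }k\ge1,\ \delta>0.
\end{equation}
Iteration proves (1).

For $s\in[0,1)$ put $\xi_j=\Theta_{s+j}^k$ and $d_j=\xi_j-\E(\xi_j\mid\mathscr F_{s+j-1})$. By \eqref{contract}, $\xi_j\le\frac12\xi_{j-1}+C+d_j$, so $\sum_0^n\xi_j\le2\xi_0+2Cn+2\sum_1^nd_j$. Also $\sup_nn^{-1}|\sum_1^nd_j|\le2\sup_n|\sum_1^nd_j/j|$, and Doob's inequality bounds the mean of this by $C\Theta_0^k$. Integrate over $s$ to get (2).

Finally, $\chi(r')\le\chi(r)(1+r'/r)$. So Lemma \ref{lem:mom}(1) and \eqref{contract}, with $\delta$ small, yield
\begin{equation}\label{wcontract}
\E\big(\chi_{t+1}^2\Theta_{t+1}^{2k}\mid\mathscr F_t\big)^{1/2}\le\chi_t\big(\tfrac12\Theta_t^k+C\1_{\{\Theta_t\le C\}}\big).
\end{equation}
The left side dominates $\E(\chi_{t+1}\Theta_{t+1}^k\mid\mathscr F_t)$. Multiply by $\1_{\{t<\tau\}}$, integrate, and use (1) on $[0,1]$ to get (3).
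\end{proof}

\subsection{Continuity and tightness}
For $r>0$, the field $w/r$ solves \eqref{SHE} with the coefficients $f_r(z)=f(rz)/r$ and $g_r(z)=g(rz)/r$. Set $f_0(z)=\mu z$ and $g_0(z)=\sigma z$. On bounded sets of $(r,z)$, these functions are jointly continuous and uniformly Lipschitz in $z$. Stopping at a high level, Gronwall's lemma and Lemma \ref{lem:mom}(1) therefore give the usual stability property:
\begin{quote}
(S) On bounded time intervals, the solution with coefficients $(f_r,\lambda g_r)$ is continuous in probability, for the supremum norm, in $\lambda$, $r\ge0$, and the initial profile. The continuity is uniform when these range over bounded sets.
\end{quote}

\begin{lemma}\label{lem:tight}
\begin{enumerate}
\item For each $R$, the laws of $w(t)/\|\phi\|_1$, for $t\in[\frac14,2]$ and $\Theta(\phi)\le R$, are tight in $\cC$.
\item The variables $m(\phi)/\underline m(w(1))$, for $\phi\in\cC$, are bounded in probability.
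\item If $\phi>0$ and $T\ge3$, then outside an event of probability $C_\phi/T$,
\[
\sup_{t\le T}\Theta_t\le T\quad\text{and}\quad\sup_{t\le T}\log\frac{\max_\T w(t)}{\min_\T w(t)}\le C_\phi\log^2T.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $r=\|\phi\|_1\le2R$ and $\phi/r\le R$. Lemma \ref{lem:mom}(1) bounds all moments of $w/r$, $f_r(w/r)$, and $g_r(w/r)$. Kolmogorov's criterion then bounds a H\"older norm of $w(t)/r$. Lemma \ref{lem:mom}(4) and $m(\phi)\ge r/(1+R)$ keep its mass away from zero.

(2) By comparison we may assume that $\phi\le1$, so that $r=m(\phi)\le2$. By Lemma \ref{lem:mom}, both $\Theta_{1/4}$ and $|\log(\|w(\frac14)\|_1/r)|$ are bounded in probability. Hence $w(\frac12)/r$ is tight by (1). Now apply (S) and strict positivity on a compact set of parameters, with $r\in[0,2]$.

(3) Call an integer $n$ good if $\underline m(w(n+1))\ge c\,m(w(n))$. By (2), for small $c$ this has conditional probability at least $\frac12$ given $\mathscr F_n$. By Lemmas \ref{lem:mom} and \ref{lem:Theta} and a union bound, the following hold up to time $T$, outside an event of probability $C_\phi/T$:
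\begin{itemize}
\item $\Theta_t\le T$;
\item from each integer time to any time in the next unit interval, $\underline m(w)$ falls and $\|w\|_\infty$ rises by at most a factor of $T$;
\item every block of $\lceil2\log_2T\rceil$ integers contains a good one.
\end{itemize}
Given $t\le T$, go back to the last good $n\le t-1$, or to time zero if there is none. This bounds $\max w(t)/\min w(t)$ by $C_\phi T^{C\log T}$.
\end{proof}

\subsection{Irreducibility}
For $R\ge1$ let
\[
\cK_R=\{\phi\in\cC:\ \|\phi\|_1\ge1/R,\ \Theta(\phi)\le R\}.
\]

\begin{lemma}\label{lem:irr}
\begin{enumerate}
\item If $O\subset\cC$ is an open neighborhood of a strictly positive function $\psi$, then $\inf\{P_t(\phi,O):\phi\in\cK_R,\ t\in[2,3]\}>0$.
\item The map $\phi\mapsto P_1(\phi,\cdot)$ is continuous in total variation at the constant function $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a compact interval $I\subset(0,\infty)$, the \emph{frozen equation} is \eqref{SHE} with $f|_I$ and $g|_I$ extended continuously by constants. Its coefficients are bounded and Lipschitz, and $|g|$ is bounded below. Its solution agrees with $w$ until it leaves $I$.

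(1) The function $P_1(\cdot,O)$ is lower semicontinuous by (S). In view of Lemma \ref{lem:tight}(1), it suffices to show that it is positive. There is a compact set $\mathsf K$ of strictly positive functions that contains $\{w(t)\}_{1/2\le t\le1}$ with positive probability. Choose $I$ so that its interior contains the ranges of $\psi$ and of all members of $\mathsf K$.

Start the frozen equation from $\phi\in\mathsf K$ and add the drift $(\psi-\phi)/s$ on $[0,s]$. By Girsanov's theorem, the new law is equivalent to the old. As $s\downarrow0$, the uniform distance between the new solution and $\phi+t(\psi-\phi)/s$ tends to zero in probability, uniformly over $\mathsf K$. Hence $P_s(\cdot,O)>0$ on $\mathsf K$ for some $s<\frac12$. Apply the Markov property at time $1-s$.

(2) We couple by a change of measure, as in Wang \cite{Wang}. Let $w$ solve the frozen equation from $1$, with $I=[\frac12,2]$. For $t<s\le1$ put $\theta=1-t/s$ and solve
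\[
\partial_tv=\partial_x^2v+\frac{f(w+\theta v)-f(w)}\theta+\lambda\frac{g(w+\theta v)-g(w)}\theta\dot W,\qquad v(0)=\phi-1.
\]
The coefficients are uniformly Lipschitz in $v$ and vanish at $v=0$, so $\E v(t,x)^2\le C\|\phi-1\|_\infty^2$. The field $w+\theta v$ solves the frozen equation from $\phi$ with the extra drift $-v/s$, and it equals $w$ at time $s$. By Girsanov's theorem and Pinsker's inequality, the two frozen laws at time $s$ differ by at most $C\|\phi-1\|_\infty/\sqrt s$. The probability of leaving $I$ by time $s$ tends to zero with $s$, uniformly for $\|\phi-1\|_\infty\le\frac14$. Let $\phi\to1$ and then $s\downarrow0$.
\end{proof}

\section{An Exact It\^o Formula}\label{sec:Ito}
Let $J$ be the sawtooth function on $\T$ given by $J(x)=(1-x)/2$ for $0<x<2$. It is odd, and $J'=\delta_0-\frac12$. Let $B=J*\xi$, where $\xi$ is a spatial white noise independent of $\dot W$, and let $\bE$ denote the average over $B$ alone. The process $B$ is stationary, and $B-B(0)$ is a Brownian bridge on $[0,2]$. With $\beta$ as in \eqref{Y}, associate to $\phi\in\cC$ the quantities
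\[
H=\log\int_\T\phi\,\e^{\beta B},\qquad q=\phi\,\e^{\beta B-H},\qquad U=J*q.
\]
Thus $q$ is a random probability density. Put $\gamma=\beta^2/2+\beta^4/12$, so that $\kappa=\mu-\gamma$.

For distinct $x,y,z\in\T$ we have $J(x-y)+J(y-z)+J(z-x)=\pm\frac12$. Square this and integrate against $q(x)q(y)q(z)$ to find that
\begin{equation}\label{three}
\int q\,(J^2*q)-2\int qU^2=\frac1{12}.
\end{equation}

\begin{lemma}\label{lem:IBP}
Let $\phi\in C^2(\T)$ be strictly positive, let $G$ be a polynomial, and put $G_1=G-G'$. Then
\[
\bE\Big[G(H)\int q\frac{\phi''}\phi\Big]=\bE\Big[G_1(H)\Big(\beta^2\int q^2-\gamma\Big)-\beta^4G_1'(H)\int qU^2\Big].
\]
\end{lemma}

\begin{proof}
First replace $B$ by $B*p_\epsilon$ and $J$ by $J*p_{2\epsilon}$, keeping the notation. Then $J(0)=0$ and $\bE[B'(x)B(y)]=J(y-x)$. Gaussian integration by parts reads $\bE[B'(x)\Gamma]=\bE[D_x\Gamma]$, where $D_x$ differentiates in the direction $J(\cdot-x)$. We have
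\[
D_xH=-\beta U(x),\qquad D_xq(y)=\beta q(y)\{J(y-x)+U(x)\}.
\]
Consequently $D_xq(x)=\beta q(x)U(x)$ and $D_xU(x)=\beta\{U(x)^2-(J^2*q)(x)\}$.

Let $h=\log\phi$. Integrate by parts in $x$ and then in $B$:
\[
\bE\Big[G(H)\int q\frac{\phi''}\phi\Big]=-\beta\,\bE\Big[G(H)\int qh'B'\Big]=-\beta^2\,\bE\Big[G_1(H)\int qh'U\Big].
\]
Next substitute $qh'=q'-\beta qB'$. For the first term, $\int q'U=\frac12-\int q\,(q*p_{2\epsilon})$. For the second, another Gaussian integration by parts gives
\[
\bE\Big[G_1(H)\int qUB'\Big]=\beta\,\bE\Big[G_1(H)\Big(2\int qU^2-\int q(J^2*q)\Big)-G_1'(H)\int qU^2\Big].
\]
No derivative of $B$ remains. Let $\epsilon\downarrow0$, using the dominating function $C\e^{C\|B\|_\infty}$, and apply \eqref{three}.
\end{proof}

Define the \emph{loss} $\ell$ and the \emph{diffusivity} $a$ by
\begin{align*}
\ell(\phi)&=\bE\int_\T\Big[\Big(\mu-\frac{f(\phi)}\phi\Big)q+\frac{\lambda^2}2\Big(\frac{g(\phi)^2}{\phi^2}-\sigma^2\Big)q^2\Big],\\
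a(\phi)&=\lambda^2\int_\T\frac{g(\phi)^2}{\phi^2}(\bE q)^2,
\end{align*}
with the quotients extended continuously to zero. Both are continuous in $(\lambda,\phi)$.

\begin{proposition}\label{pr:Ito}
The process \eqref{Y} satisfies
\begin{equation}\label{Ito}
Y_t=Y_0+\kappa t-\int_0^t\ell(w(s))\,\d s+N_t,
\end{equation}
where $N$ is a continuous local martingale with $\langle N\rangle_t=\int_0^ta(w(s))\,\d s$. The same is true for \eqref{PAM}, with $\ell=0$ and with $a$ replaced by $a_0=2\beta^2\int(\bE q)^2$.
\end{proposition}

\begin{proof}
Stop when $\|w\|_\infty+1/\|w\|_1$ becomes large. Fix $B$, put $\psi=p_\epsilon*\e^{\beta B}$, and let $H,q$ correspond to $\phi=p_\epsilon*w(t)$. Then $\e^H=\int w\psi$ is a positive semimartingale, and
\begin{equation}\label{dH}
\d H=\Big[\int q\frac{\phi''}\phi+\frac{\int f(w)\psi}{\e^H}-\frac{\lambda^2\int g(w)^2\psi^2}{2\e^{2H}}\Big]\d t+\lambda\int\frac{g(w)\psi}{\e^H}\,W(\d t\,\d x).
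\end{equation}
Average over $B$ by the stochastic Fubini theorem. Lemma \ref{lem:IBP} with $G=1$ turns the first term into $\beta^2\bE\int q^2-\gamma$. Now every term converges as $\epsilon\downarrow0$, by dominated convergence. Since $\beta^2=\lambda^2\sigma^2/2$, the limit is \eqref{Ito}.
\end{proof}

The density $q$ lies within a factor $\e^{2\beta\|B\|_\infty}$ of $\phi/\|\phi\|_1$. Hence $a$ and $\bE\int q^2$ are both comparable to $\|\phi\|_2^2/\|\phi\|_1^2\in[\frac12,\Theta]$. Because $f(z)/z$ is bounded above, it follows that
\begin{equation}\label{bounds}
\begin{gathered}
\big|Y_t-\log\|w(t)\|_1\big|\le C,\qquad c\le a\le C\Theta,\\
-\ell\le Ca,\qquad|\ell(\phi)|\le C\sE(\|\phi\|_\infty)a(\phi).
\end{gathered}
\end{equation}
In particular, $\e^{Y_t}\le C\Theta_t$ and $N$ is a square-integrable martingale.

Put $\eta_0(r)=\sE(\sqrt r)+\sqrt r$, and define
\[
\eta(r)=\frac1{\eta_0(1)}\int_1^\infty\eta_0(rz\wedge1)\frac{\d z}{z^2},\qquad\omega_k(\phi)=\eta(\|\phi\|_1)\,\Theta(\phi)^k.
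\]
Then $\eta$ is a weight, $\eta(0+)=0$, $\eta(r)\ge r\wedge1$, and $\eta\ge c\eta_0$ on $(0,1]$. Under \eqref{Dini} we also have $\int_0^1\eta(r)\,\d r/r<\infty$.

Let $r=\|\phi\|_1$. Either $\|\phi\|_\infty\le\sqrt r$ or $r\Theta(\phi)^2\ge1$. Since $\sE$ grows polynomially, \eqref{bounds} therefore provides an integer $p\ge1$, fixed from now on, such that
\begin{equation}\label{ell}
|\ell|\le C\omega_p.
\end{equation}
Every observable is also bounded by a multiple of some $\omega_k$, because $\|\phi\|_\infty\le(r\wedge1)\Theta(\phi)$.

\section{Occupation Estimates}\label{sec:occ}
Condition \eqref{Dini} is assumed in this section. We show that $w$ spends no more time in the nonlinear region than a reflected Brownian motion with drift $\kappa$ spends near its barrier.

\begin{lemma}\label{lem:tail}
For each $k$ there are numbers $\delta_R\to0$, independent of $\phi$, such that for all $R\ge1$ and all bounded stopping times $\tau$,
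\[
\E\int_0^\tau\omega_k(w)\1_{\{w\notin\cK_R\}}\,\d t\le C_\phi+\delta_RS,\quad\text{where}\quad S=|\kappa|\E\tau+\E\int_0^\tau\omega_p(w)\,\d t.
\]
\end{lemma}

\begin{proof}
For $y\le-1$ take $v$ with $v'(-\infty)=0$ and $v''=\1_{[y,y+1]}-\1_{[0,1]}$. Then $0\le v'\le1$ and $v(Y_\tau)-v(Y_0)\le1+|Y_0|$. Also $a\1_{\{Y\ge0\}}\le C\omega_p$. It\^o's formula for $v(Y)$, together with \eqref{bounds} and \eqref{ell}, gives
\begin{equation}\label{level}
\E\int_0^\tau\1_{[y,y+1]}(Y_t)\,\d t\le C(1+|Y_0|+S).
\end{equation}
This holds for $y>-1$ as well, since $\omega_p\ge c$ when $Y\ge-1$.

On $\{\|w\|_1<1/R\}$ we may replace $\eta$ by the weight $\chi=\eta\wedge\eta(1/R)$. Apply Lemma \ref{lem:Theta}(3), and note that $\Theta_t\le K$ forces $Y_t\le K'$ for a constant $K'$. By \eqref{level}, this region contributes at most
\[
K\Theta_0^k+C(1+|Y_0|+S)\sum_{j\in\mathbb Z,\ j\le K'}\big(\eta(\e^j)\wedge\eta(1/R)\big).
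\]
The sum tends to zero as $R\to\infty$, by \eqref{Dini}. The region $\{\Theta>R\}$ contributes at most $R^{-1}\E\int_0^\tau\omega_{k+1}(w)\,\d t$. By Lemma \ref{lem:Theta}(3), this is at most $CR^{-1}(\Theta_0^{k+1}+S)$.
\end{proof}

\begin{proposition}\label{pr:occ}
Fix $\phi$ and $k$. For all $T\ge1$,
\begin{equation}\label{occ1}
\E\int_0^T\omega_k(w)\,\d t\le C_\phi\big(\sqrt T+|\kappa|T\big).
\end{equation}
For every $\delta>0$ there is a compact $\mathsf K\subset\cC$, independent of $T$ and $\lambda$, such that
\begin{equation}\label{occ2}
\E\int_0^T\omega_k(w)\1_{\{w\notin\mathsf K\}}\,\d t\le C_\phi+\delta\big(\sqrt T+|\kappa|T\big).
\end{equation}
\end{proposition}

\begin{proof}
For large $b$ put $h(y)=\eta(\e^y)+\1_{[-b,\infty)}(y)$. We claim that there is a constant $A$, independent of $b$ and of the integer $j\ge1$, such that
\begin{equation}\label{up}
-\ell(w)\le A\,a(w)h(Y)+C_j\e^{-(j-1)b}\omega_{2j+1}(w).
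\end{equation}
Let $r=\|w\|_1$. If $Y\ge-b$, use $-\ell\le Ca$. If $Y<-b$ and $\|w\|_\infty\le\sqrt r$, use $|\ell|\le C\sE(\sqrt r)a$. In the remaining case $r\Theta^2\ge1$, so $-\ell\le C\Theta\le Cr^j\Theta^{2j+1}$, while $r\le C\e^{-b}$ and $r\le\eta(r)$. This proves \eqref{up}.

Fix $j>4A+1$ with $n=2j+1\ge k\vee p$, and let $K$ be the constant of Lemma \ref{lem:Theta} for the exponent $n$. Consider the scale function
\[
v(y)=\int_y^\infty\exp\Big(-4A\int_{-\infty}^zh\Big)\d z.
\]
It satisfies $0\le v\le y^-+C$, $-1\le v'<0$, and $v''=4Ah|v'|$. By \eqref{Ito} and \eqref{up}, the drift of $v(Y)$ is at least
\[
A\,a\,h(Y)|v'(Y)|-|\kappa|-C_j\e^{-(j-1)b}\omega_n.
\]
The first term is at least $c\,\e^{-4Ab}\eta(\|w\|_1)\1_{\{\Theta\le K\}}$, where $c$ does not depend on $b$. Put $Z=\E\int_0^T\omega_n(w)\,\d t$, which is finite. Lemma \ref{lem:Theta}(3) gives
\[
\big(cK^{-1}\e^{-4Ab}-C_j\e^{-(j-1)b}\big)Z\le C_\phi+\E Y_T^-+|\kappa|T.
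\]
Fix $b$ so that the coefficient of $Z$ is positive.

To bound $Y_T^-$, apply \eqref{Ito} from the last time in $[0,T]$ at which $\|w\|_1\ge1/R$, or from time zero if there is none:
\[
Y_T^-\le C+|Y_0|+\log R+|\kappa|T+2\sup_{t\le T}|N_t|+C\int_0^T\omega_p(w)\1_{\{w\notin\cK_R\}}\,\d t.
\]
Here $\E\sup_{t\le T}|N_t|\le C_\phi\sqrt T$. By Lemma \ref{lem:tail}, the integral has mean at most $C_\phi+\delta_R(|\kappa|T+Z)$. For large $R$ the term $\delta_RZ$ is absorbed, and \eqref{occ1} follows.

Finally, \eqref{wcontract} and the Cauchy--Schwarz inequality give
\[
P_1(\omega_k\1_{\mathsf K^c})\le C\omega_k\,P_1(\cdot,\mathsf K^c)^{1/2}.
\]
Choose $R$ large and use Lemma \ref{lem:tail} off $\cK_R$. Then use Lemma \ref{lem:tight}(1) to choose $\mathsf K$ so that $P_1(\cdot,\mathsf K^c)$ is small on $\cK_R$. Together with \eqref{occ1}, this gives \eqref{occ2}.
\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{sec:pf1}
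We use three standard facts about a Harris recurrent chain \cite[Chapters 10, 13, and 17]{MT}. It has a $\sigma$-finite invariant measure $\pi$, unique up to a factor. If $\pi$ is finite and the chain is aperiodic, then its law converges in total variation from every starting point. If $\pi$ is infinite, then each set of finite measure is almost surely visited with frequency zero.

\subsection{Two observations}
Off $\cK_R$ we have $|\ell|\le C(\eta(1/R)+1/R)\Theta^{p+1}$. Also, $\langle N\rangle_T=O(T)$ by Lemma \ref{lem:Theta}(2), so $N_T/T\to0$. That lemma and \eqref{Ito} show that, almost surely,
\begin{equation}\label{dich}
\frac1T\int_0^T\1_{\cK_R}(w)\,\d t\to0\ \text{ for all }R\quad\Longrightarrow\quad\frac{Y_T}T\to\kappa.
\end{equation}

Next, let $\mathcal A_R$ be the event that $w$ visits $\cK_R$ at arbitrarily large times, and suppose that
\begin{equation}\label{rec}
\P\big(\textstyle\bigcup_R\mathcal A_R\big)=1\quad\text{for every }\phi\in\cC.
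\end{equation}
By Lemma \ref{lem:irr}(1) and the conditional Borel--Cantelli lemma, $w$ visits each neighborhood of each strictly positive function at infinitely many integer times. If $P_1(1,D)>0$, then $P_1(\cdot,D)$ is bounded below near $1$ by Lemma \ref{lem:irr}(2). So $D$ is also visited infinitely often, and the chain $\{w(n)\}$ is Harris recurrent.

For such $D$ and every $n\ge3$, the function $P_n(\cdot,D)$ is positive everywhere, so the chain is aperiodic. Moreover, $\inf_{\cK_R}P_3(\cdot,D)>0$. Choosing $D$ with $\pi(D)<\infty$ shows that $\pi(\cK_R)<\infty$.

For $t\in(0,1)$, the measure $\pi P_t$ is $P_1$-invariant, and it is $\sigma$-finite because $\pi P_tP_{1-t}=\pi$. Hence $\pi P_t=c(t)\pi$. The function $c$ is measurable and multiplicative, with $c(1)=1$. Thus $\pi$ is invariant in continuous time.

\subsection{The case $\kappa<0$}
Fix $R$, and first let $\Theta(\phi)\le3$. By Lemma \ref{lem:Theta}(2), with probability at least $\frac34$ we have $\int_0^t\Theta^p_s\,\d s\le C(1+t)$ for all $t$. For $\theta,D>0$, with probability at least $1-\e^{-2\theta D}$ we have $N_t\le D+\theta\langle N\rangle_t$ for all $t$. On both events, and until $\|w\|_1$ reaches a level $r$,
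\[
Y_t\le Y_0+D+\kappa t+C(\theta+\eta(r))(1+t).
\]
Choose $\theta$ and $r<1/R$ so that $C(\theta+\eta(r))\le|\kappa|$, and then take $D$ large. If $\|\phi\|_1$ is small enough, then with probability at least $\frac12$ the mass never reaches $r$.

These conditions on $\phi$ hold in a neighborhood of a small constant function. By Lemma \ref{lem:irr}(1), the probability of $\mathcal A_R$ is bounded away from $1$ on $\cK_R$. L\'evy's zero-one law then gives $\P(\mathcal A_R)=0$ for every starting point. By \eqref{dich}, $Y_T/T\to\kappa$. Apply Lemma \ref{lem:tight}(3) from time $1$, along $T=2^n$, to obtain part (1). In particular, there is no invariant law on $\cC$.

\subsection{The case $\kappa>0$}
Since $\e^{Y_T}\le C\Theta_T$, we have $Y_T^+/T\to0$ in probability. So the hypothesis of \eqref{dich} fails almost surely, which implies \eqref{rec}. If $\pi$ were infinite, each chain $\{w(s+n)\}_n$ would visit each $\cK_R$ with frequency zero. Integration over $s\in[0,1)$ would give the hypothesis of \eqref{dich}. Hence $\pi$ is finite, and part (2) follows.

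\subsection{The case $\kappa=0$}
Take $k=p$ in Lemma \ref{lem:tail}, choose $R$ with $\delta_R\le\frac12$, and let $\tau$ be the hitting time of $\cK_R$. The lemma, applied to $\tau\wedge T$, shows that
\[
\E\int_0^\tau\omega_p(w)\,\d t\le2C_\phi.
\]
On $\{\tau=\infty\}$ the loss integral in \eqref{Ito} therefore converges. Since $\langle N\rangle_\infty=\infty$, and Brownian motion spends infinite time above every level, $\int_0^\infty a(w)\1_{\{Y\ge0\}}\,\d t=\infty$ on that event. But $a\1_{\{Y\ge0\}}\le C\omega_p$. So $\tau<\infty$ almost surely. As $R$ does not depend on $\phi$, the Markov property yields \eqref{rec}.

By \eqref{occ1}, $T^{-1}\E\int_0^T(\omega_1(w)\wedge1)\,\d t\to0$. Since $\omega_1>0$ on $\cC$, the law of $w(t)$ cannot converge in total variation to a law on $\cC$. Hence $\pi_c$ is infinite, which proves part (3).

The final assertion of the theorem holds because $\{0\}$ and $\cC$ are both absorbing.\qed

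\section{Proof of Theorem \ref{th:2}}\label{sec:pf2}
There are two averaging principles. The time spent in the nonlinear region is distributed according to $\pi_c$. During the remaining time, the shape of $w$ is in equilibrium for the linear equation. We prove these in turn, and then read off the limit theorems from \eqref{Ito}.

\subsection{The nonlinear region}
Call $G:\cC\to\R$ a \emph{test function} if it is continuous and $|G(\phi)|\le1\wedge\|\phi\|_1$.

\begin{lemma}\label{lem:limit}
Let $k\ge p$ and $\lambda_n\to\lambda_c$. Let $\nu_n$ be random measures on $\cC$ such that the measures $\omega_k\,\E\nu_n$ are bounded and tight. Suppose that $\nu_n(P_1^{\lambda_n}G-G)\to0$ in probability for every test function $G$. Then the random finite measures $\omega_k\nu_n$ are tight, and each limit in law is a random nonnegative multiple of $\omega_k\pi_c$.
\end{lemma}

\begin{proof}
Tightness follows from Markov's inequality and Prokhorov's theorem. Let $\omega_k\nu$ be a limit. By Lemma \ref{lem:mom}(1), $|P_1^\lambda G|\le C\omega_k$. By (S), $P_1^{\lambda_n}G$ converges uniformly on compact sets to the continuous function $P_1^{\lambda_c}G$. Hence $\nu(P_1^{\lambda_c}G-G)=0$ almost surely. Countably many test functions determine the measures involved, so $\nu$ is invariant for the critical chain. That chain is Harris recurrent, and the claim follows.
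\end{proof}

\begin{proof}[Proof of part (1)]
Let $\lambda<\lambda_c$. Take $\phi=1$ in Lemma \ref{lem:Theta}(1) and Proposition \ref{pr:occ}, and let time tend to infinity. Theorem \ref{th:1}(2) and truncation give
\begin{equation}\label{stat}
\pi_\lambda(\Theta^k)\le C,\qquad\pi_\lambda(\omega_k)\le C\kappa,\qquad\pi_\lambda(\omega_k\1_{\mathsf K^c})\le\delta\kappa.
\end{equation}
In equilibrium, $Y_T/T\to0$ in probability. So \eqref{Ito} and the ergodic theorem yield the exact balance
\begin{equation}\label{sum}
\pi_\lambda(\ell)=\kappa(\lambda).
\end{equation}
By \eqref{stat}, Lemma \ref{lem:limit} applies to $\pi_\lambda/\kappa$. By \eqref{ell} and \eqref{sum}, each limit $\nu$ has $\nu(\ell)=1$, and so is a nonzero multiple of $\pi_c$. Thus $\pi_c(\omega_k)<\infty$ and $\pi_c(\ell)>0$. \emph{Normalize $\pi_c$ by $\pi_c(\ell)=1$.} Then the limit is unique, and
\begin{equation}\label{conv}
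\kappa^{-1}\omega_k\pi_\lambda\to\omega_k\pi_c\quad\text{weakly, for every }k\ge p.
\end{equation}
This contains part (1).
\end{proof}

\subsection{The linear region}
We need one known result about \eqref{PAM}; see \cite{GK} for the convergence, and \cite{FQ} and \cite[\S4]{BGK} for the invariant law.
\begin{quote}
(E) The shape $\rho(t)=u(t)/\|u(t)\|_1$ is a Markov process, and the law $\varpi$ of $\e^{\beta B}/\int\e^{\beta B}$ is invariant for it. For every bounded Lipschitz $G$ on $C(\T)$, $\E G(\rho(t))\to\varpi(G)$ as $t\to\infty$, uniformly in the initial profile.
\end{quote}
Proposition \ref{pr:var} in the appendix shows that $\varpi(a_0)=\Sigma^2(\lambda)$.

\begin{lemma}\label{lem:avg}
For each $\delta>0$ there are $n$ and $C_\delta$ such that, for all $\phi\in\cC$ and all $\lambda$ sufficiently close to $\lambda_c$,
\[
\E\Big|\frac1n\int_0^na(w)\,\d t-\Sigma^2\Big|\le\delta\,\Theta(\phi)^2+C_\delta\,\omega_1(\phi).
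\]
\end{lemma}

\begin{proof}
The left side is always at most $C\Theta(\phi)$. So it suffices to bound it by $\delta$ when $\Theta(\phi)\le C/\delta$ and $r=\|\phi\|_1$ is below a threshold of our choice.

Multiply $a$ and $a_0$ by a Lipschitz cutoff in $\|\cdot\|_\infty/\|\cdot\|_1$. If the cutoff is high enough, this changes the left side and $\varpi(a_0)$ by at most $\delta/4$ each, for all $n$; see Lemma \ref{lem:Theta}(1). The truncated $a_0$ is a bounded Lipschitz function of the shape. By (E) and the Markov property, its time averages for \eqref{PAM} at level $\lambda_c$ converge in $L^2$, uniformly in the initial profile. Fix $n$ so that this error is at most $\delta/4$.

Now let $(\lambda,r)\to(\lambda_c,0)$. By (S), $w/r$ is uniformly close on $[0,n]$ to the linear solution from $\phi/r$. Its mass is bounded below in probability, by Lemma \ref{lem:mom}(4). So the two truncated time averages eventually differ by at most $\delta/4$ in mean.
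\end{proof}

\subsection{The stationary law}
\begin{proof}[Proof of part (2)]
Fix $s>0$, start $w$ from $\pi_\lambda$, and put $V_t=\e^{s\kappa Y_t}$. For $s\kappa\le1$ we have $V_t\le C\Theta_t$. The drift of $V$ has mean zero. After division by $s\kappa^2$, this says that
\[
\E\big[V_0\big(1+\tfrac s2a(w(0))\big)\big]=\kappa^{-1}\E\big[V_0\,\ell(w(0))\big].
\]
By \eqref{conv}, the right side tends to $\pi_c(\ell)=1$.

By stationarity, $\E[V_0(a(w(0))-\Sigma^2)]$ is the average of $\E[V_t(a(w(t))-\Sigma^2)]$ over $t\in[0,n]$. For fixed $n$, the moments of $Y_t-Y_0$ are bounded by \eqref{Ito} and \eqref{stat}. So replacing $V_t$ by $V_0$ costs $O(\kappa)$. Lemma \ref{lem:avg} and \eqref{stat} bound what remains by $C\delta+C_\delta\kappa$. Hence
\[
\E\,\e^{s\kappa Y_0}\to(1+s\Sigma^2/2)^{-1}\qquad\text{for all }s>0.
\]
Since $\e^{Y_0}$ has bounded moments, the same limit holds with $Y_0\wedge0$ in place of $Y_0$. Thus $-\kappa Y_0$ converges to the stated exponential law.

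Finally, $\max w(1)/\min w(1)$ is bounded in probability, by \eqref{stat} and Lemmas \ref{lem:mom}(1) and \ref{lem:tight}(2). Therefore $\kappa\|\log w(1)-Y_1\|_\infty\to0$ in probability.
\end{proof}

\subsection{The reflected limit}
\begin{proof}[Proof of part (3)]
Fix $T$. Below, $o(1)$ denotes a process that tends to zero in probability, uniformly on $[0,T]$. Set
\[
x_t=\kappa t/\varepsilon+\varepsilon N_{t/\varepsilon^2},\qquad y_t=\varepsilon Y_{t/\varepsilon^2},\qquad\nu_t=\varepsilon\int_0^{t/\varepsilon^2}\delta_{w_\varepsilon(s)}\,\d s.
\]

\emph{Step 1: the martingale.} Apply Lemma \ref{lem:avg} from each time $s\le t/\varepsilon^2$ and integrate over $s$. Lemma \ref{lem:Theta}(1) and \eqref{occ1} give
\[
\E\big|\varepsilon^2\langle N\rangle_{t/\varepsilon^2}-\Sigma^2t\big|\le C\delta+C_\delta\varepsilon+Cn\varepsilon^2.
\]
By the martingale central limit theorem, $x\Rightarrow X$.

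\emph{Step 2: the occupation measure.} We claim that, for every observable $F$,
\begin{equation}\label{ratio}
\nu_t(F)=\pi_c(F)\,\nu_t(\ell)+o(1).
\end{equation}
Let $G$ be a test function. For each $s\in[0,1)$, the variables $G(w_\varepsilon(s+j+1))-P_1G(w_\varepsilon(s+j))$ are martingale differences in $j$. By Doob's inequality and \eqref{occ1},
\[
\E\sup_{t\le T}|\nu_t(P_1G-G)|^2\le C\varepsilon^2\Big(1+\E\int_0^{T/\varepsilon^2+2}G(w_\varepsilon)^2\,\d s\Big)\le C\varepsilon.
\]
Let $t_\varepsilon$ be the first time at which $|\nu_t(F)-\pi_c(F)\nu_t(\ell)|$ attains its maximum over $[0,T]$. Since $\nu_{t_\varepsilon}\le\nu_T$, Proposition \ref{pr:occ} and the last display show that Lemma \ref{lem:limit} applies to $\nu_{t_\varepsilon}$. Every limit is a multiple of $\pi_c$, and so annihilates $F-\pi_c(F)\ell$. This proves \eqref{ratio}.

\emph{Step 3: reflection.} By Lemma \ref{lem:irr}(1), $\pi_c$ charges $\{\|\phi\|_1>1\}$. Let $F_0$ be the multiple of $(\|\phi\|_1-1)^+$ with $\pi_c(F_0)=1$, and put $L_t=\nu_t(F_0)$. By \eqref{Ito} and \eqref{ratio},
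\[
y=x-L+o(1).
\]
Lemma \ref{lem:tight}(3) gives $y\le o(1)$. As $L$ is nondecreasing, $L_t\ge\max_{s\le t}x_s-o(1)$.

On the other hand, $L$ increases only when $y\ge-C\varepsilon$. Let $s$ be the first time that $L$ takes the value $L_t$. Then either $s=0$ or $y_s\ge-C\varepsilon$, and in both cases $L_t\le x_s+o(1)$. Therefore
\[
L_t=\max_{s\le t}x_s+o(1),\qquad\text{and so}\qquad(y,L)\Rightarrow(X-X^*,X^*).
\]
By \eqref{ratio}, $\nu_t(F)=\pi_c(F)L_t+o(1)$. By Lemma \ref{lem:tight}(3), $\|\varepsilon\log w_\varepsilon(t/\varepsilon^2)-y_t\|_\infty=o(1)$. This finishes the proof.
\end{proof}

\appendix
\section{The Variance}
\begin{proposition}\label{pr:var}
For every $\lambda>0$, $\varpi(a_0)=\Sigma^2(\lambda)$.
\end{proposition}

\begin{proof}
The shape of $u$ does not depend on $\mu$, so take $\mu=\gamma$. Start from $u(0)=\e^{\beta\tilde B}$, where $\tilde B$ is an independent copy of $B$. Apply It\^o's formula to $H^2$ using \eqref{dH}, invoke Lemma \ref{lem:IBP} with $G(H)=2H$, and let $\epsilon\downarrow0$ as before. The terms that involve $\int q^2$ cancel, and $\bE H^2$ has drift $2\gamma-2\beta^4\bE\int qU^2$.

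By Proposition \ref{pr:Ito}, $(\bE H)^2$ has drift $a_0$. The difference $\bE H^2-(\bE H)^2$ is a bounded function of the stationary shape, so the two drifts have equal means. With \eqref{three}, this gives
\[
\varpi(a_0)=\beta^2+\beta^4\,\E\iint\big(\tfrac14-J(x-y)^2\big)q(x)q(y)\,\d x\,\d y.
\]
Here $\E$ averages over both bridges, and $q\propto\e^{\beta(B+\tilde B)}$ has the law of the density proportional to $\e^{\sqrt2\beta B}$.

If $x-y\equiv d\in(0,2)$, then $\frac14-J(d)^2=d(2-d)/4$. Cut $\T$ at a uniform point and lay it out as $[0,2]$. The squared distance between $x$ and $y$ becomes $d^2$ with probability $1-d/2$, and $(2-d)^2$ otherwise. Its mean is $d(2-d)$. Since $q$ is stationary,
\begin{equation}\label{two}
\varpi(a_0)=\beta^2+\tfrac12\beta^4\,\E\operatorname{Var}(q),
\end{equation}
where $\operatorname{Var}(q)$ is the variance of $q$ as a density on $[0,2]$.

Put $t=\beta^2$, let $\mathsf b$ be a Brownian bridge from $0$ to $0$ on $[0,t]$, and define
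\[
A(z)=\int_0^t\e^{2\mathsf b(s)+2zs/t}\,\d s.
\]
The substitution $s=tx/2$ shows that $\E\operatorname{Var}(q)=\partial_z^2\E\log A(z)|_{z=0}$. A classical formula for exponential functionals of Brownian motion \cite{MY} states that, for $s\ge0$,
\[
\E\exp\Big(-\frac{s\e^z}{A(z)}\Big)=\frac{\Psi(s+\cosh z)}{\Psi(\cosh z)},\qquad\text{where }\Psi(\cosh r)=\e^{-r^2/(2t)}.
\]
Frullani's integral then gives
\[
\E\log A(z)=z+\int_0^\infty\Big(\frac{\Psi(s+\cosh z)}{\Psi(\cosh z)}-\e^{-s}\Big)\frac{\d s}s.
\]
The function $\Psi$ is smooth at $1$, and it decays faster than any power, as do its derivatives. We may thus differentiate twice under the integral. With $1+s=\cosh r$,
\begin{align*}
\E\operatorname{Var}(q)&=\int_0^\infty\big(\Psi'(1+s)-\Psi'(1)\Psi(1+s)\big)\frac{\d s}s\\
&=\frac1t\int_0^\infty\e^{-r^2/(2t)}\,\frac{\sinh r-r}{\cosh r-1}\,\d r.
\end{align*}
The last quotient is the derivative of $r\coth(r/2)$. An integration by parts gives
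\[
\E\operatorname{Var}(q)=-\frac2t+\frac1{t^2}\int_0^\infty r^2\coth(r/2)\,\e^{-r^2/(2t)}\,\d r.
\]
Insert this into \eqref{two} and use $2t=(\lambda\sigma)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BD}]
The limit in \cite{GK} does not depend on the initial profile, so start from $\varpi$. Then $\log u(t,x)-Y_t$ is stationary in $t$, and $Y_t-Y_0-\kappa t=N_t$. By (E), the ergodic theorem, and Proposition \ref{pr:var}, $\langle N\rangle_t/t\to\Sigma^2(\lambda)$. The martingale central limit theorem gives the result.
\end{proof}

\end{document}
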